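\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Facts}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rs}{\mathord{\restriction}}
\newcommand{\om}{\mathrm{om}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dom}{\mathrm{dom}}

\begin{document}
\title{Chains in digraphs and two-cardinal models\\ with a prescribed standard part}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any given structure can be made, by forcing, the standard part of all the two-cardinal models of one first-order sentence. In particular, for each $n\geq 2$ it is consistent, relative to an inaccessible cardinal, that the quantifier ``there are at least $\aleph_n$'' characterizes the well-ordering $(\omega_n,<)$.
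\end{abstract}

\section{Introduction}

This article concerns the expressive power of two-cardinal logic and of the logics $L(Q_\alpha)$. We study it by means of a new theorem on long chains in digraphs. A \emph{$(\kappa,\mu)$-model} is a structure of cardinality $\kappa$ in which a distinguished unary predicate $U$ has cardinality $\mu$. The logic $L(Q_\alpha)$ adds to first-order logic the formulas $Q_\alpha x\,\varphi(x,\overline{y})$, which say that $\varphi$ has at least $\aleph_\alpha$ solutions.

Our main result is that every structure can consistently be described up to isomorphism in these logics, with the help of auxiliary symbols. Let $M$ be a structure of cardinality at most $\mu^+$ in a finite vocabulary. If $2^\mu=\mu^+$, then in some ccc extension there is a first-order sentence which has $(\mu^{++},\mu)$-models, and in all of them a fixed predicate carries a copy of $M$ and the universe is well-ordered in type $\mu^{++}$. If $\mu$ is regular and there is an inaccessible above it, the same can be forced for $(\mu^{++},\mu^+)$-models, and hence for a single cardinality quantifier.

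The classical theorems point in the opposite direction. The logic $L(Q_1)$ is countably compact and recursively axiomatizable~\cite{Kei}. By Chang's theorem~\cite{Cha}, so is $L(Q_{\alpha+1})$ if $\aleph_\alpha$ is regular and GCH holds. Such logics cannot even describe $(\omega,<)$. The published result closest to ours is due to Shelah~\cite{Sh604}: countable compactness can fail for $(\aleph_2,\aleph_0)$-models. Whether a single $L(Q_\alpha)$ with $\alpha>0$ can fail to be recursively axiomatizable is asked in~\cite[p.~199]{Sch}, and was reported open in~\cite{Ken}. It follows from our theorem that this can happen at every successor of an uncountable regular cardinal, and that the set of valid sentences can then compute any real given in advance.

In Section 2 we fix a sequence of finite digraphs $H_i$, and we ask which of them can be omitted by a small digraph carrying a long chain of $\omega$-sequences modulo finite. Theorem~\ref{chains} says that the answer can be a prescribed ideal on $\omega$. The plan of forcing many objects that avoid finite configurations, while no single object avoids them all, comes from~\cite{Sh604}. Our forcing adapts to digraphs the Hechler-style posets used to embed orders in $({}^\omega\omega,<^*)$; see Farah~\cite{Far}. Its analysis starts from Kunen's isomorphism of names~\cite{Kun}. The digraphs $H_i$ are modelled on the antichains that graph theorists obtain from girth and chromatic number~\cite{Erd,HN}, and the maps of Definition~\ref{gadgets}(3) are the acyclic homomorphisms of~\cite{FHM}. For gap one we also use Mitchell's collapse and his argument that it adds no branches~\cite{Mit}.

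Section 3 contains the application. Its starting point is the paper of Casanovas and Shelah~\cite{CS}, where the compactness of a generalized quantifier is used to build a compactly expandable model, that is, a structure $M$ whose logic with standard part $M$ has a compactness theorem. We go the other way, and put the logic with an arbitrary standard part inside the logic of a generalized quantifier.

Throughout, $\kappa,\lambda,\mu$ are infinite cardinals. In forcing, $r\leq q$ means that $r$ is stronger. A \emph{J\'onsson algebra} on $\lambda$ is an algebra with countably many finitary operations and no proper subalgebra of cardinality $\lambda$.

\section{Chains in digraphs}

We begin with the finite combinatorics and then turn to forcing.

\begin{defi}
\begin{enumerate}
\item A \emph{digraph} is a set with a binary relation $\to$. Subsets carry the induced relation. Two vertices are \emph{adjacent} if there is an edge between them in some direction. A digraph is \emph{linear} if $\to$ is a strict linear order.
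\item A \emph{cycle} of length $l\geq1$ is a sequence $x_0\to\dots\to x_l=x_0$, repetitions allowed. A digraph without cycles is \emph{acyclic}.
\item A \emph{homomorphism} is a map that sends edges to edges. $X$ \emph{omits} $H$ if there is no homomorphism from $H$ into $X$.
\item For $f,g:\omega\to X$ we write $f\to^*g$ if $f(m)\to g(m)$ for all but finitely many $m$. A \emph{$\kappa$-chain in $X$} is a sequence $(f_\alpha:\alpha<\kappa)$ such that $f_\alpha\to^*f_\beta$ whenever $\alpha<\beta$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{erdos}
For all $g,k\geq1$ there are $s\geq1$ and a finite digraph with at least $ks$ vertices and no cycle of length $\leq g$, such that for any two disjoint sets of $s$ vertices there is an edge from the first to the second.
\end{lemma}
\begin{proof}
This is the argument of~\cite{Erd}. Let $n=2ks$ and $\rho=n^{-1+1/(2g)}$. On $n$ vertices, make each ordered pair of distinct vertices an edge independently with probability $\rho$. The expected number of cycles of length $\leq g$ without repetitions is at most $g\sqrt n$. The probability that some pair of disjoint sets of size $s$ lacks the required edge is at most $4^n\exp(-\rho s^2)$, which tends to $0$ as $s$ grows. So for large $s$ some outcome has all the required edges and at most $n/2$ such cycles. Delete a vertex from each of these cycles.
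\end{proof}

\begin{defi}\label{gadgets}
\begin{enumerate}
\item We define $d_i,s_i,B_i$ and $n_i=|B_i|$ by recursion. Let $d_0=1$, and $d_i=1+\max_{j<i}2n_j$ for $i>0$. Let $s_i,B_i$ be given by Lemma~\ref{erdos} for $g=d_i+2$ and $k=16d_i$. We take the first witnesses in some effective list, so that the sequence is recursive.
\item $H_i$ has two vertices $b^-,b^+$ for each $b\in B_i$. Its edges are the \emph{inner} edges $b^-\to b^+$, and the \emph{outer} edges $a^+\to b^-$ for $a\to b$ in $B_i$. For a digraph $X$ we put
\[\om(X)=\{i<\omega: X\text{ omits }H_i\}.\]
\item $H_j^\circ$ is $H_j$ together with a new vertex $\circ$ and an edge from $\circ$ to each old vertex. A finite digraph $Y$ \emph{lies over} $H_j$ if there is a map $\varphi:Y\to H_j^\circ$ whose fibres are acyclic and which sends every edge between different fibres to an edge.
\item Let $z\subsetneq\omega$. A digraph $X$ is \emph{$z$-rich} if, whenever $Y$ lies over some $H_j$ with $j\notin z$ and $T\subseteq Y$ is linear (possibly empty), every homomorphism from $T$ into $X$ extends to $Y$.
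\end{enumerate}
\end{defi}

A finite acyclic digraph lies over every $H_j$. If $Y$ lies over $H_j$, a cycle of $Y$ is not contained in a fibre, so it yields a cycle of $H_j$ which is no longer. Hence $Y$ has no cycle of length $\leq d_j+2$. In particular it has none of length $\leq3$, and none of length $\leq 2n_i$ for $i<j$.

\begin{lemma}\label{rich}
For each $z\subsetneq\omega$ there is a $z$-rich digraph $X$ on $\omega$, without loops, such that $z\subseteq\om(X)$.
\end{lemma}
\begin{proof}
We build $X$ as a union of finite \emph{pieces} $Y_t$, $t<\omega$, each lying over some $H_j$ with $j\notin z$. The piece $Y_t$ meets the union of the earlier ones in a linear set $T_t$, ordered in the same way on both sides, and every edge belongs to some piece. By induction, a set of pairwise adjacent vertices is contained in one piece, so no cycle of length $\leq3$ ever appears. Therefore a homomorphism from a linear digraph into the part already built is an isomorphism onto its image, and we can glue a new piece along it. With the usual bookkeeping, $X$ is countably infinite and $z$-rich.

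For each $t>0$ choose $t'<t$ with $T_t\subseteq Y_{t'}$, and join $t$ to $t'$. This makes the indices into a tree in which the pieces containing a given vertex form a subtree. Suppose that $i\in z$ and $h:H_i\to X$ is a homomorphism. We keep only a finite initial set of pieces, covering the range of $h$. If $t,t'$ are joined, let $W(t,t')$ be the union of the pieces on the $t'$ side of the tree, with $Y_t$ removed. Call these sets the \emph{wings} at $t$. The wings at $t$ partition the complement of $Y_t$, and there are no edges between different wings. The vertices of $Y_t$ adjacent to a vertex of $W(t,t')$ lie in the linear set $Y_t\cap Y_{t'}$.

Call a wing \emph{heavy} if it contains $h(b^-)$ for more than half of the $b\in B_i$. If there were a heavy wing at every node of our finite tree, then for some $t,t'$ both $W(t,t')$ and $W(t',t)$ would be heavy. But these two sets are disjoint. So we may fix $t$ with no heavy wing. Let $Y=Y_t$ lie over $H_j$ by means of $\varphi$, with $j\notin z$. Thus $j\neq i$.

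\emph{Claim}. Fewer than $2s_id_i$ vertices $b\in B_i$ satisfy $h(b^+)\in Y$, and the same holds for $h(b^-)\in Y$.

\emph{Proof of the claim}. Otherwise choose $2s_i$ vertices $b$ with $h(b^+)\in Y$. If $j<i$ then $|H_j^\circ|\leq d_i$, and we choose them with $\varphi(h(b^+))$ constant. The chosen set contains a cycle of $B_i$ of length $\leq n_i$. For if it were acyclic, we could list it so that all edges go forward, and there would be no edge from the second half to the first.

For each edge $a\to b$ of this cycle we have $h(a^+)\to h(b^-)\to h(b^+)$. If $h(b^-)\notin Y$, the two ends lie in a common linear set, and since $X$ has no cycle of length $\leq3$ we get $h(a^+)\to h(b^+)$. In either case $Y$ contains a directed path of length $1$ or $2$ from $h(a^+)$ to $h(b^+)$. These paths form a cycle in $Y$ of length $\leq2n_i$. If $j>i$ this is impossible. If $j<i$, each path has both ends in one fibre, and it stays in that fibre because $H_j^\circ$ has no cycle of length $2$. Then a fibre contains a cycle, which is again impossible. For $h(b^-)$ use the paths $a^-\to a^+\to b^-$. The claim follows.

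Since $n_i\geq16d_is_i$, for more than $3n_i/4$ vertices $b$ both $h(b^-)$ and $h(b^+)$ are outside $Y$, and hence in the same wing. Each wing receives at most $n_i/2$ of these vertices. Collect wings one by one until they receive at least $n_i/8$. The remaining wings then receive at least $n_i/8$ too. As $n_i/8\geq s_i$, there is an edge $a\to b$ of $B_i$ from the first group to the second. Now $h(a^+)\to h(b^-)$ joins different wings, a contradiction.
\end{proof}

\begin{defi}\label{forcing}
Let $\Gamma$ be a set of \emph{colours}. For each $c\in\Gamma$ fix $z_c\subsetneq\omega$ and a $z_c$-rich digraph $X_c$ on $\omega$. Let $D$ be a digraph whose vertices are coloured by $\Gamma$, with edges only between vertices of the same colour.
\begin{enumerate}
\item A \emph{solution} on $F\subseteq D$ is a map from $F$ to $\omega$ that sends the edges of each colour $c$ to edges of $X_c$. A set $S\subseteq D$ is \emph{full} if for every finite $F\subseteq D$, every solution on $F\cap S$ extends to a solution on $F$.
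\item A condition $q\in\F(D)$ consists of a finite $F_q\subseteq D$, a \emph{height} $l_q<\omega$, and an arbitrary function $q:F_q\times l_q\to\omega$. We put $r\leq q$ if $F_r\supseteq F_q$, $l_r\geq l_q$, $r\supseteq q$, and $r(\cdot,m)\rs F_q$ is a solution whenever $l_q\leq m<l_r$. The condition $q\rs S\in\F(S)$ is the restriction of $q$ to $F_q\cap S$, with the same height.
\item We view $\kappa\times\Gamma$ as a coloured digraph in which $(\alpha,c)$ has colour $c$, and $(\alpha,c)\to(\beta,c)$ if and only if $\alpha<\beta$.
\end{enumerate}
\end{defi}

Notice that the edges of $D$ affect the order of $\F(D)$, but not its set of conditions.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Let $S\subseteq D$ be full. If $s\in\F(S)$ and $s\leq q\rs S$, there is some $r\leq q$ with $r\rs S=s$. Hence $\F(S)$ is a complete suborder of $\F(D)$ and restriction is a projection. We say that $r$ \emph{lifts} $s$.
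\item Let $\sigma$ be regular and uncountable. Among any $\sigma$ conditions of $\F(D)$ there are $\sigma$ such that any finitely many of them have their union as a common extension. In particular, $\F(D)$ is ccc.
\item Every subset of $\kappa\times\Gamma$ is full, and $\F(\kappa\times\Gamma)$ adds a $\kappa$-chain in each $X_c$.
\item Let $G\subseteq\F(\kappa\times\Gamma)$ be generic, let $S\subseteq\kappa\times\Gamma$ be in $V$, and let $G_S=G\cap\F(S)$. Let $b\in V[G]$ be a sequence of ordinals of regular uncountable length. If all its proper initial segments are in $V[G_S]$, then $b\in V[G_S]$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{1}. Put $F_r=F_q\cup F_s$ and $l_r=l_s$. For $l_q\leq m<l_s$, obtain the missing values by extending the solution $s(\cdot,m)\rs(F_q\cap S)$ to $F_q$.

\emph{2}. By the $\Delta$-system lemma, $\sigma$ of the conditions have the same height and agree on their common vertices.

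\emph{3}. A finite set of vertices of one colour is linear, so richness gives fullness. Since $\emptyset$ is full, heights can always be increased. A new vertex can be added with arbitrary values. So the generic defines functions $f_{\alpha,c}:\omega\to\omega$, and any condition containing $(\alpha,c)$ and $(\beta,c)$, with $\alpha<\beta$, forces $f_{\alpha,c}\to^*f_{\beta,c}$.

\emph{4}. $V[G]$ is a generic extension of $V[G_S]$ by $\R=\{q:q\rs S\in G_S\}$. We first check that $\R\times\R$ is ccc in $V[G_S]$. Suppose that $s$ forces some name to be an antichain indexed by $\omega_1$. For each $\xi<\omega_1$ choose $s_\xi\leq s$ which decides the $\xi$-th member to be $(q^0_\xi,q^1_\xi)$ and extends both $q^e_\xi\rs S$. Lift $s_\xi$ to $r^e_\xi\leq q^e_\xi$. By \emph{2} there are $\xi\neq\eta$ such that $r^e_\xi\cup r^e_\eta$ extends $r^e_\xi$ and $r^e_\eta$, for $e=0,1$. Then $s_\xi\cup s_\eta$ forces two members of the antichain to be compatible, a contradiction.

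The rest is a known argument (see~\cite{Mit,Ung}). Work in $V[G_S]$, below a condition forcing that $\dot b$ is new and its proper initial segments are old. For $\xi<\omega_1$ choose recursively an ordinal $\eta_\xi$ and two conditions which decide $\dot b\rs\sup_{\zeta<\xi}(\eta_\zeta+1)$ in the same way and $\dot b(\eta_\xi)$ in different ways. These pairs form an uncountable antichain in $\R\times\R$.
\end{proof}

The next lemma is the main point of the construction. A finite condition mentions only finitely many colours, and this is enough to close up a long chain into a homomorphic image of any $H_i$ that those colours allow.

\begin{lemma}\label{core}
Let $\kappa$ be regular and uncountable, with $|\Gamma|<\kappa$ and $\theta^{\aleph_0}<\kappa$ for all $\theta<\kappa$. Let $\dot Y$ be an $\F(\kappa\times\Gamma)$-name for a digraph on an ordinal $\nu<\kappa$. For $\alpha<\kappa$ let $w_\alpha$ be a condition and $\dot g_\alpha$ a name for a function from $\omega$ to $\nu$. Assume that for $\alpha<\beta$ every common extension of $w_\alpha$ and $w_\beta$ forces $\dot g_\alpha\to^*\dot g_\beta$ in $\dot Y$. Then for some finite $K\subseteq\Gamma$, some extension of some $w_\alpha$ forces $\om(\dot Y)\subseteq\bigcup_{c\in K}z_c$.
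\end{lemma}
\begin{proof}
We use nice names. There are countable sets $A_\alpha\subseteq\kappa$ such that $w_\alpha$ and $\dot g_\alpha$ are a condition and a name of $\F(A_\alpha\times\Gamma)$. The triples $(A_\alpha,w_\alpha,\dot g_\alpha)$ have fewer than $\kappa$ isomorphism types. So by the $\Delta$-system lemma we find $\alpha<\beta$ and $\gamma<\kappa$ such that:
\begin{itemize}
\item $\dot Y$ is an $\F(R)$-name, where $R=\gamma\times\Gamma$;
\item $A_\alpha\cap\gamma=A_\beta\cap\gamma$, and $A_\alpha\smallsetminus\gamma$ lies entirely below $A_\beta\smallsetminus\gamma$;
\item there is an order isomorphism of $A_\alpha$ onto $A_\beta$ carrying $w_\alpha,\dot g_\alpha$ to $w_\beta,\dot g_\beta$.
\end{itemize}
Let $S_0=(A_\alpha\smallsetminus\gamma)\times\Gamma$ and $S_1=(A_\beta\smallsetminus\gamma)\times\Gamma$. We will use further disjoint copies $S_v$ of $S_0$. Each $R\cup S_v$ is a copy of the digraph $R\cup S_0$, and has its own copies $w^v,\dot g^v$ of $w_\alpha,\dot g_\alpha$. For $u\neq v$ let $D(u,v)$ be the digraph on $R\cup S_u\cup S_v$ in which each colour is linear, with $R$ before $S_u$ before $S_v$. It is isomorphic over $R$ to $D(0,1)\subseteq\kappa\times\Gamma$. By Lemma~\ref{basic}(1) and absoluteness:
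\begin{equation}\label{pair}
\text{in }\F(D(u,v)),\text{ every common extension of }w^u,w^v\text{ forces }\dot g^u\to^*\dot g^v.
\end{equation}

Choose $p\leq w^0\cup w^1$ in $\F(D(0,1))$ and $m_0<\omega$ such that $p$ forces $\dot g^0(m)\to\dot g^1(m)$ for all $m\geq m_0$. Let $K$ be the set of colours occurring in $F_p$. Fix $i\notin\bigcup_{c\in K}z_c$ and $s\leq p\rs R$ in $\F(R)$. It suffices to find an extension of $s$ forcing that $\dot Y$ does not omit $H_i$.

Let $E$ be the coloured digraph on $R\cup\bigcup_{v\in H_i}S_v$ with the following edges:
\begin{itemize}
\item those of $R\cup S_v$, for each $v\in H_i$;
\item all those of $D(u,v)$, for each outer edge $u\to v$;
\item those of $D(u,v)$ with colour in $K$, for each inner edge $u\to v$.
\end{itemize}
Consider a finite subset of $E$ of colour $c$. If $c\in K$, it lies over $H_i$ (send $R$ to $\circ$ and $S_v$ to $v$), and $i\notin z_c$. If $c\notin K$, it is acyclic, because the only edges between different copies go from some $S_{a^+}$ to some $S_{b^-}$. By richness, any subset of $E$ which is linear in each colour is full in $E$. This applies to $R$, to each $R\cup S_v$, and to $D(u,v)$ for each outer edge $u\to v$.

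Let $q_0\in\F(E)$ consist of $p\rs R$, a copy of $p\rs S_0$ on each $S_{b^-}$, and a copy of $p\rs S_1$ on each $S_{b^+}$. It extends every $w^v$. We extend $q_0$ finitely many times, always by lifting.
\begin{enumerate}
\item Lift $s$.
\item For each outer edge $u\to v$ in turn, use (\ref{pair}) to extend the restriction of the current condition to $D(u,v)$ so that, for some $m_{uv}$, it forces $\dot g^u(m)\to\dot g^v(m)$ for all $m\geq m_{uv}$. Lift this extension.
\item Fix $m$ above $m_0$ and all $m_{uv}$. For each $v\in H_i$ in turn, extend the restriction to $R\cup S_v$ so that it decides a value $y_v$ for $\dot g^v(m)$. Lift this extension.
\end{enumerate}

Let $q$ be the resulting condition and let $u\to v$ be an edge of $H_i$. Regard $q'=q\rs(R\cup S_u\cup S_v)$ as a condition of $\F(D(u,v))$. There it extends $q\rs(R\cup S_u)$ and $q\rs(R\cup S_v)$, so it forces $\dot g^u(m)=y_u$ and $\dot g^v(m)=y_v$. If the edge is outer, $q'$ forces $y_u\to y_v$ by step 2. If it is inner, then $q_0\rs(R\cup S_u\cup S_v)$ is the copy of $p$. Every edge of $D(u,v)$ between vertices of this copy has colour in $K$, and so is an edge of $E$. Hence $q'$ extends the copy of $p$ in $\F(D(u,v))$, and again it forces $y_u\to y_v$.

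Since $\dot Y$ is an $\F(R)$-name, in both cases $y_u\to y_v$ is already forced by $q\rs R$. Thus $q\rs R\leq s$ forces that $v\mapsto y_v$ is a homomorphism from $H_i$ into $\dot Y$.
\end{proof}

\begin{theorem}\label{chains}
Let $\lambda$ be regular and uncountable, and let $z_c\subsetneq\omega$ for $c<\lambda$. Assume one of the following.
\begin{itemize}
\item[] Case 1: $\lambda=\mu^+=2^\mu$ and $\kappa=\lambda^+$.
\item[] Case 2: $\mu=\lambda$ and $\kappa>\lambda$ is inaccessible.
\end{itemize}
Then there is a forcing extension, ccc in Case 1, which preserves all cardinals and cofinalities $\leq\lambda$, and in which $\kappa=\lambda^+$ and the following hold.
\begin{enumerate}
\item For each $c<\lambda$ there is a digraph $X_c$ on $\omega$ without loops which has a $\kappa$-chain and satisfies $z_c\subseteq\om(X_c)$.
\item If a digraph $Y$ of cardinality $\leq\lambda$ has a $\kappa$-chain, then $\om(Y)$ is covered by finitely many sets $z_c$.
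\item If $\sigma\leq\mu$ is regular and uncountable and $\mathcal B\subseteq{}^{<\sigma}\mu$ has cardinality $\leq\mu$, then fewer than $\kappa$ functions from $\sigma$ to $\mu$ have all their proper initial segments in $\mathcal B$.
\item Every J\'onsson algebra on $\lambda$ of the ground model is still a J\'onsson algebra.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $X_c$ from Lemma~\ref{rich}, let $\Gamma=\lambda$, and let $\F=\F(\kappa\times\Gamma)$. In both cases item 1 will follow from Lemma~\ref{basic}(3). We leave item 4 to the end.

\emph{Case 1}. We force with $\F$. Since $\lambda^{\aleph_0}=\lambda$, Lemma~\ref{core} applies, with all $w_\alpha$ equal to any condition forcing that $(\dot g_\alpha:\alpha<\kappa)$ is a chain in $\dot Y$. This gives item 2. A set $\mathcal B$ as in item 3 belongs to $V[G_S]$ for some $S$ of cardinality $\leq\mu$. By Lemma~\ref{basic}(4), so do all the functions in question, and in $V[G_S]$ we have $2^\mu=\lambda$.

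\emph{Case 2}. We recall Mitchell's forcing~\cite{Mit}. Let $\C$ be the poset of finite partial functions from $\kappa\times\omega$ to $\omega$, and $\C_\beta$ its restriction to $\beta\times\omega$. Let $\T$ be the set of functions $t$ with domain in $[\kappa]^{<\lambda}$ such that $t(\beta)$ is a nice $\C_{\beta+1}$-name for a function from some ordinal below $\lambda$ into $\beta+1$. The poset $\M$ consists of the pairs $(p,t)\in\C\times\T$, with $(p',t')\leq(p,t)$ if $p'\supseteq p$, $\dom(t')\supseteq\dom(t)$, and $p'$ forces $t'(\beta)\supseteq t(\beta)$ for all $\beta\in\dom(t)$. We order $\T$ by putting $t'\leq t$ if $(\emptyset,t')\leq(\emptyset,t)$. Then $\T$ is ${<}\lambda$-closed, and the identity is a projection of the product $\C\times\T$ onto $\M$.

We force with $\PP=\F\times\M$. Since $\F\times\C$ is ccc, Easton's lemma shows that every sequence of ordinals of length $<\lambda$ in the extension is already added by $\F\times\C$. So cardinals and cofinalities $\leq\lambda$ are preserved. For $w=(q,p,t)$ and $\gamma<\kappa$ let
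\[w\rs\gamma=(q\rs(\gamma\times\Gamma),\ p\rs(\gamma\times\omega),\ t\rs\gamma).\]
These restrictions form a complete suborder $\PP_\gamma=\F(\gamma\times\Gamma)\times\M_\gamma$ of cardinality $<\kappa$, with generic filter $G_\gamma$. Every extension of $w\rs\gamma$ in $\PP_\gamma$ lifts to an extension of $w$, by Lemma~\ref{basic}(1). Two conditions are compatible if they have the same restriction to $\gamma$ and use disjoint sets of ordinals $\geq\gamma$ as coordinates. By the $\Delta$-system lemma, $\PP$ is $\kappa$-cc. Each $\beta<\kappa$ is collapsed to cardinality $\leq\lambda$, so $\kappa$ becomes $\lambda^+$.

Suppose that $w$ forces $\dot Y$, a digraph on $\nu\leq\lambda$, to be a counterexample to item 2. For each $\alpha<\kappa$ choose $w_\alpha\leq w$ and an $\F\times\C$-name $\dot g_\alpha$ for a function from $\omega$ to $\nu$, such that $w_\alpha$ forces $\dot g_\alpha$ to be the $\alpha$-th member of the chain. Passing to a subsequence, we find $\gamma$ such that $\dot Y$ is a $\PP_\gamma$-name, all $w_\alpha\rs\gamma$ are equal, and the $w_\alpha$ use pairwise disjoint sets of coordinates $\geq\gamma$.

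Force with $\M_\gamma$ below the common $\M_\gamma$-part of the $w_\alpha$, and call the resulting model $V'$. In $V'$ the cardinal $\kappa$ is inaccessible, and $\dot Y,\dot g_\alpha$ become names for $\F\times\C'$, where $\C'$ is the part of $\C$ on coordinates $\geq\gamma$. After reindexing these coordinates, $\F(\kappa\times(\Gamma\cup\{*\}))$ embeds densely in $\F\times\C'$. Here $*$ is a new colour, $z_*=\emptyset$, and $X_*$ has all possible edges, including loops. Let $w'_\alpha$ be the $\F\times\C'$-part of $w_\alpha$.

Suppose that some $r\leq w'_\alpha,w'_\beta$ forces over $V'$ an absolute statement about $\dot Y,\dot g_\alpha,\dot g_\beta$, where possibly $\alpha=\beta$. Choose a condition of $\M_\gamma$, below the common part, which forces this fact. Together with $r$ and the $\T$-parts of $w_\alpha,w_\beta$ on coordinates $\geq\gamma$, it makes up a common extension of $w_\alpha,w_\beta$ in $\PP$ forcing the same statement. It follows first that the $w'_\alpha$ satisfy the hypothesis of Lemma~\ref{core} in $V'$. It follows next, from the conclusion of that lemma, that some extension of $w$ forces $\om(\dot Y)$ to be covered by finitely many $z_c$. This contradiction proves item 2.

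For item 3 choose $\gamma$ with $\mathcal B\in V[G_\gamma]$. Since $\kappa$ is inaccessible there, it suffices to show that if $b:\sigma\to\mu$ has all its proper initial segments in $V[G_\gamma]$, then $b\in V[G_\gamma]$. By Lemma~\ref{basic}(4), applied over the extension by $\M$, the function $b$ is added by $\F(\gamma\times\Gamma)\times\M$. We write the conditions of this poset as $(a,t)$, with $a\in\F(\gamma\times\Gamma)\times\C$. Suppose that $(a_*,t_*)$ forces $\dot b$ to be a counterexample.

\emph{Claim}. If $a\leq a_*$ and $t\leq t_*$, there are $t'\leq t$, $\eta<\sigma$, and $a^0,a^1\leq a$ with the same restriction to $\gamma$, such that $(a^0,t')$ and $(a^1,t')$ force different values for $\dot b(\eta)$.

\emph{Proof of the claim}. There are two extensions $(a^0,t^0),(a^1,t^1)$ of $(a,t)$ with the same restriction to $\gamma$ that force different values for some $\dot b(\eta)$. Otherwise, by lifting, extensions with compatible restrictions would never disagree, and $(a,t)$ would force that $\dot b$ can be computed from $G_\gamma$. Extend the Cohen parts $p^0,p^1$ of $a^0,a^1$ so that they differ at some $(\gamma,n)$. For $\beta\in\dom(t^0)\cup\dom(t^1)$, let $t'(\beta)$ name $t^e(\beta)$ if $\beta\in\dom(t^e)$ and the restriction of $p^e$ to $\beta+1$ is in the generic. Otherwise let it name $t(\beta)$, or $\emptyset$ if $t(\beta)$ is undefined. The clauses for $e=0$ and $e=1$ coincide if $\beta<\gamma$ and exclude each other if $\beta\geq\gamma$. Then $t'\leq t$ and $(a^e,t')\leq(a^e,t^e)$, as required.

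Take a countable elementary submodel $\mathcal N$ of a large $H(\chi)$ containing all these objects. List as $(a_n:n<\omega)$ the extensions of $a_*$ in $\mathcal N$. Starting with $t_0=t_*$, apply the claim inside $\mathcal N$ to $a_n,t_n$ to get $t_{n+1},\eta_n,a^0_n,a^1_n$. Let $t_\omega$ be a lower bound of the $t_n$, and let $\xi=\sup_n(\eta_n+1)<\sigma$. Some $((q,p),t)\leq(a_*,t_\omega)$ forces $\dot b\rs\xi=\dot d$ for a $\PP_\gamma$-name $\dot d$.

The restriction of $(q,p)$ to the coordinates in $\mathcal N$ is some $a_n$. Write $a^e_n=(q',p^e)$. By Lemma~\ref{basic}(1), $q$ and $q'$ have a common extension $q''$. For $e=0,1$, the condition $((q'',p\cup p^e),t)$ extends both $((q,p),t)$ and $(a^e_n,t_{n+1})$. These two conditions have the same restriction to $\gamma$. Extend that restriction to decide $\dot d(\eta_n)$, and lift the extension to both. They now force the same value for $\dot b(\eta_n)$, a contradiction. This proves item 3.

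Finally we prove item 4, in both cases. It suffices to do so for the forcing $\F\times\C\times\T$, where the last two factors are trivial in Case 1. Suppose that $(a,t)$ forces $\dot Z$ to be a subalgebra of cardinality $\lambda$ omitting $\delta$. For $\xi<\lambda$ choose $a_\xi\leq a$, decreasing $t_\xi\leq t$, and $\beta_\xi\geq\xi$ such that $(a_\xi,t_\xi)$ forces $\beta_\xi\in\dot Z$. As in Lemma~\ref{basic}(2), there is a set $I$ of $\lambda$ indices such that any finitely many $a_\xi$ with $\xi\in I$ have a common extension. In the ground model $\{\beta_\xi:\xi\in I\}$ generates the whole algebra, so a finite part of it generates $\delta$. Then some extension of $(a,t)$ forces $\delta\in\dot Z$, a contradiction.
\end{proof}

\begin{remark}\label{inacc}
If $\kappa>\lambda$ is inaccessible and we force with $\F$ alone, the proof of Case 1 gives item 1, item 2 for all digraphs of cardinality $<\kappa$, and item 3 for all $\mu<\kappa$.
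\end{remark}

\section{Standard parts}

In this section $M$ is a structure in a finite vocabulary, which we may assume to be relational.

\begin{defi}
Let $\mu<\kappa$.
\begin{enumerate}
\item A structure $N$ with a distinguished unary predicate $A$ has \emph{standard part $M$} if its vocabulary contains that of $M$, and the structure induced on $A^N$ in the vocabulary of $M$ is isomorphic to $M$.
\item A first-order sentence \emph{characterizes $M$ in $(\kappa,\mu)$} if it has a $(\kappa,\mu)$-model and all its $(\kappa,\mu)$-models have standard part $M$.
\item The pair $(\kappa,\mu)$ is \emph{countably compact} if a countable first-order theory has a $(\kappa,\mu)$-model whenever each of its finite subsets has one.
\end{enumerate}
\end{defi}

Allowing only structures with standard part $M$ gives the $M$-logic of Morley~\cite{Mor}. Casanovas~\cite{Cas} showed that its compactness properties are those of satisfiability in expansions of $M$. Up to isomorphism, the $(\kappa,\mu)$-models are the expansions of a set of cardinality $\kappa$ with a subset of cardinality $\mu$. So item 3 is the compact expandability of this very simple structure, restricted to countable theories. Suppose now that $\psi$ characterizes $M$ in $(\kappa,\mu)$, and that a theory $\Sigma$ shares with $\psi$ only symbols of $M$. Then $\Sigma$ holds in an expansion of $M$ if and only if its relativization to $A$, together with $\psi$, has a $(\kappa,\mu)$-model. In this sense two-cardinal logic then contains $M$-logic.

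The first three facts below show the limits of what can be proved. The last one supplies the J\'onsson algebras.

\begin{fact}\label{facts}
\begin{enumerate}
\item $L(Q_1)$ is countably compact and recursively axiomatizable~\cite{Kei}.
\item If $\mu^{\aleph_0}=\mu$, then $(\kappa,\mu)$ is countably compact (see~\cite{Sh8}).
\item If there is no inaccessible cardinal in $L$, then every pair $(\mu^+,\mu)$ is countably compact (see the introduction of~\cite{Sh604}).
\item There is a J\'onsson algebra on $\mu^+$ if $2^\mu=\mu^+$~\cite{EHR}, and also if $\mu$ is regular (Tryba~\cite{Try}, and independently Woodin).
\end{enumerate}
\end{fact}

Let $\mu,\lambda,\kappa$ be as in one of the two cases of Theorem~\ref{chains}, and let $|M|\leq\lambda$. We assume that the universe of $M$ is a subset $A$ of $\lambda$, and a subset of $\omega$ if $M$ is countable. Let $M^+$ be the structure on $\lambda$ with the usual order $\prec$, the set $A$, the relations of $M$, the constant $0$, the successor function, an injective pairing function, and a binary function $J$. If $\lambda$ carries a J\'onsson algebra, we fix one and let $J(n,x)$ be the value of its $n$-th operation at the tuple coded by $x$ through iterated pairing. Otherwise $J$ is arbitrary. Every substructure of $M^+$ contains $\omega$, and hence is a subalgebra of the fixed algebra.

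Add $\lambda$ Cohen reals $(r_\alpha:\alpha<\lambda)$ in ${}^\omega2$. This preserves the hypotheses of Theorem~\ref{chains}, and by the last paragraph of its proof it preserves J\'onsson algebras on $\lambda$. Up to renaming of variables there are finitely many unnested atomic and negated atomic formulas in the vocabulary of $M^+$. List them as $\ell_e(\overline{x})$; they include $x=x$ and $x\neq y$. Fix a recursive injective coding $\langle\cdots\rangle$ of finite objects by natural numbers. For reals $u_1,\dots,u_k$, where $k$ is the number of variables of $\ell_e$, put
\[z(e;u_1,\dots,u_k)=\{\langle e,u_1\rs n,\dots,u_k\rs n\rangle:n<\omega\}.\]
These sets are infinite, and two of them with different parameters have finite intersection. Let $(z_c:c<\lambda)$ list the finite initial segments of $\omega$ and the sets $z(e;r_{\alpha_1},\dots,r_{\alpha_k})$ such that $M^+\models\ell_e(\alpha_1,\dots,\alpha_k)$. Then in every further extension:
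\begin{enumerate}
\item[(a)] $\omega$ is not covered by finitely many $z_c$;
\item[(b)] if $z(e;u_1,\dots,u_k)$ is covered by finitely many $z_c$, then $(u_1,\dots,u_k)=(r_{\alpha_1},\dots,r_{\alpha_k})$ for some tuple such that $M^+\models\ell_e(\alpha_1,\dots,\alpha_k)$.
\end{enumerate}
From now on we work in the extension given by Theorem~\ref{chains} for this list.

Let $\mathrm{PA}^-$ be the usual finite theory of nonnegative parts of discretely ordered rings. We take the vertices of each $H_i$ to be natural numbers. Recursive functions are representable in $\mathrm{PA}^-$. So there is a formula $\varepsilon(i,j,j')$ which, for standard $i$, defines exactly the edges $j\to j'$ of $H_i$ in every model of $\mathrm{PA}^-$.

\begin{defi}\label{psi}
The vocabulary of the sentence $\psi$ contains that of $M^+$, unary predicates $\Omega,U,P$, and finitely many further symbols for the relations and functions mentioned below. Subscripts are arguments. The sentence is the conjunction of these axioms.
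\begin{enumerate}
\item $\Omega\subseteq U\subseteq P$. The set $P$ is closed under the operations of $M^+$ and is linearly ordered by $\prec$. In Case 1, for each $a\in P$ a given function injects $\{b\in P:b\prec a\}$ into $U$. In Case 2, $U=P$.
\item The universe is linearly ordered by $<$, and $\iota_x$ injects $\{y:y<x\}$ into $P$. For $a\in P$, the map $h_{x,a}$ is strictly increasing from $\{y<x:\iota_x(y)\prec a\}$ into $(P,\prec)$.
\item $\Omega$, with its own operations and order, is a model of $\mathrm{PA}^-$. For $s\in\Omega$, $\val_s$ is a function from $\Omega$ to $\Omega$. Changing one value of $\val_s$ to any element of $\Omega$ gives some $\val_{s'}$.
\item For $c\in P$, $\to_c$ is a relation on $\Omega$ without loops, and each $f_{c,x}$ is a function from $\Omega$ to $\Omega$. If $x<y$, then $f_{c,x}(m)\to_c f_{c,y}(m)$ for all sufficiently large $m\in\Omega$.
\item For all $c\in P$, all $x$, and all $m\in\Omega$, some $\val_s$ agrees with $f_{c,x}$ below $m$.
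\item For $c\in P$, $Z_c\subseteq\Omega$. If $i\in Z_c$ and $s\in\Omega$, there are $j,j'$ such that $\varepsilon(i,j,j')$ holds and $\val_s(j)\to_c\val_s(j')$ fails.
\item For each $k\in\Omega$, some $Z_c$ contains all elements of $\Omega$ below $k$.
\item For $a\in P$, $\rho_a$ is a function from $\Omega$ to $\{0,1\}$. For each $e$, if $a_1,\dots,a_k\in P$ satisfy $\ell_e$, then some $Z_c$ contains $z(e;\rho_{a_1},\dots,\rho_{a_k})$.
\end{enumerate}
In axiom 8 we use any arithmetical definition of $z(e;\cdots)$ which is correct when $\Omega$ is standard.
\end{defi}

\begin{remark}\label{model}
$\psi$ has a $(\kappa,\mu)$-model.
\end{remark}
\begin{proof}
Take the ordinal $\kappa=\lambda^+$, with $\Omega=\omega$, $U=\mu$, and $M^+$ on $P=\lambda$. The domain of $h_{x,a}$ has order type $<\lambda$, so these maps exist. Let the $\val_s$ list the eventually zero functions. Put $Z_c=z_c$ and $\rho_\alpha=r_\alpha$, and use the digraphs and chains of Theorem~\ref{chains}(1).
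\end{proof}

\begin{prop}\label{decode}
Let $N\models\psi$, with $|N|\geq\kappa$ and $|U^N|\leq\mu$. Then:
\begin{enumerate}
\item $\Omega^N$ is standard.
\item $P^N$, in the vocabulary of $M^+$, is isomorphic to a substructure of $M^+$ of cardinality $\lambda$.
\item $(N,<)$ is a well-ordering of type $\kappa$.
\end{enumerate}
\end{prop}
\begin{proof}
We drop the superscript $N$. By axiom 1, $|P|\leq\lambda$. By axiom 2, every element has at most $|P|$ predecessors. Hence $|P|=\lambda$, $|N|=\kappa$, and there is an increasing sequence $(x_\alpha:\alpha<\kappa)$ in $N$.

We first show that $\Omega$ has cofinality $\aleph_0$. Otherwise let $(m_\xi:\xi<\sigma)$ be increasing and cofinal in $\Omega$, with $\sigma\leq\mu$ regular and uncountable. Fix $c\in P$. By axiom 5 there are at most $\mu$ restrictions $f_{c,x}\rs m_\xi$, and we number them by ordinals below $\mu$. Let $b_x(\xi)$ be the number of $f_{c,x}\rs m_\xi$. Since $b_x(\xi)$ determines $b_x\rs\xi$, the functions $b_x$ have at most $\mu$ proper initial segments altogether. By axiom 4 the functions $f_{c,x}$ are pairwise different, and so are the $b_x$. This contradicts Theorem~\ref{chains}(3).

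So let $(m_n:n<\omega)$ be increasing and cofinal in $\Omega$. For $c\in P$, the functions $n\mapsto f_{c,x_\alpha}(m_n)$ form a $\kappa$-chain in the digraph $(\Omega,\to_c)$. By axiom 3, every map from a finite set of standard numbers into $\Omega$ is a restriction of some $\val_s$. Hence, by axiom 6, this digraph omits $H_i$ for every standard $i\in Z_c$. Theorem~\ref{chains}(2) now gives:
\begin{equation}\label{cover}
\text{for each }c\in P,\text{ the set }Z_c\cap\omega\text{ is covered by finitely many }z_d,\ d<\lambda.
\end{equation}

\emph{1}. If $k\in\Omega$ were nonstandard, axiom 7 would give some $Z_c\supseteq\omega$. This contradicts (\ref{cover}) and (a).

\emph{2}. By \emph{1}, each $\rho_a$ is a real. Apply axiom 8, (\ref{cover}) and (b) to the formula $x=x$. We get $\rho_a=r_{\pi(a)}$ for a unique $\pi(a)<\lambda$. Applying them to the other formulas $\ell_e$, we see that $N\models\ell_e(a_1,\dots,a_k)$ implies $M^+\models\ell_e(\pi(a_1),\dots,\pi(a_k))$. So $\pi$ is an embedding.

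\emph{3}. By \emph{2}, $(P,\prec)$ is a well-ordering of type $\lambda$. Suppose that $x>y_0>y_1>\cdots$. As $\lambda$ is regular and uncountable, some $a\in P$ lies above all $\iota_x(y_n)$. Then the elements $h_{x,a}(y_n)$ form a decreasing sequence in $P$, which is impossible. So $N$ is well-ordered, and its proper initial segments have cardinality $\leq\lambda$.
\end{proof}

\begin{theorem}\label{main}
Let $M$ be a structure in a finite vocabulary.
\begin{enumerate}
\item Assume $|M|\leq\mu^+=2^\mu$. Then in some ccc extension a first-order sentence characterizes $M$ in $(\mu^{++},\mu)$.
\item Assume $|M|\leq\lambda$, where $\lambda$ is regular and uncountable and there is an inaccessible cardinal above $\lambda$. Assume also that $M$ is countable, or that $\lambda$ carries a J\'onsson algebra (for instance, that $\lambda$ is the successor of a regular cardinal). Then in some extension preserving all cardinals $\leq\lambda$, a first-order sentence characterizes $M$ in $(\lambda^+,\lambda)$.
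\end{enumerate}
Moreover, all the two-cardinal models in question are well-ordered by $<$, in type $\mu^{++}$ and $\lambda^+$ respectively.
\end{theorem}
\begin{proof}
Use Remark~\ref{model} and Proposition~\ref{decode}, in Case 1 and Case 2 respectively. In Case 1 there is a J\'onsson algebra on $\lambda=\mu^+$, by Facts~\ref{facts}(4). A substructure of $M^+$ of cardinality $\lambda$ contains $A$ if $M$ is countable. If $J$ codes a J\'onsson algebra, the substructure is all of $M^+$, by Theorem~\ref{chains}(4).
\end{proof}

\begin{cor}
Let $\aleph_\alpha$ be regular and uncountable, with an inaccessible cardinal above it, and let $x\subseteq\omega$. In some extension preserving all cardinals $\leq\aleph_\alpha$:
\begin{enumerate}
\item There is a satisfiable sentence of $L(Q_{\alpha+1})$ all of whose models are well-ordered by $<$ in type $\omega_{\alpha+1}$.
\item Neither $L(Q_{\alpha+1})$ nor the pair $(\aleph_{\alpha+1},\aleph_\alpha)$ is countably compact.
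\item The set of valid sentences of $L(Q_{\alpha+1})$ computes $x$ and is $\Pi^1_2$-hard.
\end{enumerate}
\end{cor}
\begin{proof}
Take $\lambda=\aleph_\alpha$ and $M=(\omega,<,x)$. Let $\psi'$ be the conjunction of $\psi$, $Q_{\alpha+1}y\,(y=y)$ and $\neg Q_{\alpha+1}y\,U(y)$. Proposition~\ref{decode} applies to every model of $\psi'$, and this gives \emph{1}. For \emph{2}, add a constant and say that it is an element of $\Omega$ above each numeral.

For \emph{3}, we have $n\in x$ if and only if $\psi'$ implies that the $n$-th element of the standard part lies in its distinguished set. A $\Sigma^1_2$ statement says that for some $y\subseteq\omega$, a certain tree on $\omega$ which is uniformly recursive in $y$ is well-founded. Add to $\psi'$ a predicate for $y$, and a function from this tree into $(P,\prec)$ which decreases strictly along the tree order. The resulting sentence is satisfiable if and only if the statement is true.
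\end{proof}

\begin{remark}
Theorem~\ref{main}(1) needs no large cardinals. With $\mu=\aleph_0$ it shows that $L(Q_1,Q_2)$ can characterize any given structure of cardinality $\leq\aleph_1$. By Facts~\ref{facts}, in Theorem~\ref{main}(2) the inaccessible cannot be dropped and $\lambda$ cannot be $\aleph_0$.

Weakly inaccessible cardinals $\kappa=\aleph_\kappa$ can be treated by means of Remark~\ref{inacc}. Take $\psi$ as in Case 2, and replace axiom 2 by the $L(Q_\kappa)$-sentence saying that $<$ is a linear order, that the universe has cardinality $\geq\kappa$, and that $P$ and all sets $\{y:y<x\}$ have cardinality $<\kappa$. The proof of Proposition~\ref{decode} then shows that $\Omega$ is standard and that $P$ embeds in $M^+$. The method does not apply to a single quantifier $Q_\alpha$ when $\aleph_\alpha$ is singular or the successor of a singular cardinal.
\end{remark}

\end{document}
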